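\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\WW}{\mathbb W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Ls}{\mathscr L}
\newcommand{\Ss}{\mathscr S}
\newcommand{\IC}{\mathscr{IC}}
\newcommand{\mf}{\mathfrak}
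\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Weighted $L_2$ Hodge filtration]{Hodge filtration of weighted $L_2$-cohomology and coherent intersection cohomology of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The square integrable forms on a Shimura variety with values in a locally homogeneous variation of Hodge structure represent the intersection complex of the Baily-Borel compactification, and Looijenga showed that this respects the Hodge filtrations. We extend his theorem to weighted $L_p$-forms, for all weights and all $1\le p<\infty$. The Hodge filtered complex represents one of Morel's weight truncations, except at certain critical weights, where it represents no complex of Hodge modules. We deduce a version of the Zucker conjecture for the $L_2$-Dolbeault complex of an arbitrary automorphic vector bundle.
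\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be a Shimura variety, $X^*$ its Baily-Borel compactification and $\EE$ a locally homogeneous polarized variation of Hodge structure on $X$. By the Zucker conjecture, proved in \cite{Lo1}, \cite{SS}, \cite{LR}, the square integrable $\EE$-valued forms represent the intersection complex of $X^*$. Harris and Zucker \cite{HZ3} conjectured that the filtration of forms by type then corresponds to Saito's Hodge filtration. A local form of this statement is the main theorem of Looijenga's paper \cite{Lo2}, which also reports a second proof by Ni \cite{Ni}.

The $L_2$-complex is one member of a family. Following Franke \cite{Fr} one can insert in the norm a weight $r^t$, where $t$ has one real coordinate for each simple rational root, and one can replace $L_2$ by $L_p$. Nair \cite{Na1} related Franke's complexes to the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM}, and $L_p$-cohomology for large $p$ is treated in \cite{Zu4} and \cite{Ni}. Weighted cohomology in turn underlies the complexes of mixed Hodge modules $M_t$ given by Morel's weight truncation (\cite{Mo}, \cite{Na2}, \cite{Ni}). We prove that the filtration by type is the Hodge filtration of $M_t$ for every $t$ and $p$ for which this is possible (Theorem \ref{thm:main}). A condition on Hodge weights singles out the critical $t$. If $t$ is not critical, there is a canonical filtered quasi-isomorphism. If $t$ is critical, the graded pieces of the analytic complex do not even have coherent cohomology. Looijenga's theorem is the case $t=0$, $p=2$.

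The weights also allow us to dispense with the local system. Twisting by the canonical bundle amounts to a change of weight, and after such a twist every irreducible automorphic vector bundle $\Vc$ is a Hodge bundle. This leads to two algebraic complexes of coherent sheaves $\IC^+(\Vc)\to\IC^-(\Vc)$ on $X^*$. The square integrable harmonic $\Vc$-valued forms are always the image of the induced map on cohomology. The $L_2$-Dolbeault complex has coherent cohomology precisely when the two complexes agree, and it then represents them (Theorem \ref{thm:coh}). This covers the bundles of singular infinitesimal character, such as that of modular forms of weight one, which do not occur in the graded de Rham cohomology of any $\EE$. To our knowledge, comparisons of this kind for general $\Vc$ were available only for the limiting conditions of moderate growth and rapid decay (\cite{Ha}, \cite{HZ1}, \cite{HZ3}, \cite{Su}).

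The local Hecke operators of \cite{Lo1} are central to the proof. We show that they control the coherent sheaves that make up the Hodge filtration, much as Frobenius controls an $\ell$-adic complex in \cite{Mo}, and we obtain the comparison map by summing a geometric series in these operators. Coherence is proved by varying $t$, using the reduction to constant terms of Zucker \cite{Zu2} and Franke \cite{Fr}, in the Dolbeault form found in \cite{HZ1}. We use Saito's theory and the theorem of Looijenga and Rapoport on weights in the local cohomology of $X^*$. We use neither the Zucker conjecture nor \cite{Lo2}.

\section{Mixed Hodge modules}

\subsection{Weight truncation}\label{ss:trunc}
Let $Z$ be a projective variety with a topologically locally trivial algebraic stratification, whose strata $i_S:S\subset Z$ are smooth and whose open stratum is $j:X\subset Z$. If an object of $D^b\MHM(S)$ has locally constant cohomology sheaves, then these are variations of mixed Hodge structure. We call their weight graded pieces its \emph{constituents}, and we measure weights on the fibers. We only consider objects that are constructible for the stratification.

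Morel's results (\cite[\S3]{Mo}; see \cite[\S2.2]{Ni} for Hodge modules) say that for real $a$, every such $N$ on $S$ lies in a functorial triangle $w_{<a}N\to N\to w_{\ge a}N$ that separates the constituents of weight $<a$ from those of weight $\ge a$, and that $\RHom(w_{<a}N,w_{\ge a}N')=0$. Let a real number $a_S$ be given for each $S\ne X$, and consider the $M\in D^b\MHM(Z)$ for which
\begin{equation}\label{eq:trunc}
w_{\ge a_S}i_S^*M=0\quad\text{and}\quad w_{<a_S}i_S^!M=0\qquad (S\ne X).
\end{equation}
Restriction to $X$ does not change $\RHom$ between such objects. Let $\EE$ be a polarizable variation of rational Hodge structure on $X$, placed in degree $0$. It has a unique extension that satisfies \eqref{eq:trunc}. To construct it, start with $N=j_*\EE$ and, for the boundary strata in order of decreasing dimension, replace $N$ by the fiber of
\begin{equation}\label{eq:step}
N\to i_{S*}w_{\ge a_S}i_S^*N .
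\end{equation}

\subsection{The de Rham complex on a singular variety}\label{ss:dr}
Embed $Z$ in a projective manifold $Y$, with ideal $I$. Let $\Rc$ be the sheaf restriction to $Z$ of the holomorphic de Rham algebra of $Y$, with the filtration familiar from infinitesimal cohomology:
\[
F^i\Rc=\textstyle\bigoplus_k I^{\max(i-k,0)}\Omega^k_Y .
\]
Then $\Gr^0\Rc=\Oc_Z$, and $\Gr^i\Rc$ is a bounded complex of coherent $\Oc_Z$-modules. Locally $Y$ is the product of a minimal ambient manifold and a polydisc. So by the formal Poincar\'e lemma, a map of ambient manifolds that is the identity on $Z$ induces a quasi-isomorphism on $\Gr\Rc$.

Let $\DF(\Rc)$ be the derived category of filtered differential graded $\Rc$-modules. For a mixed Hodge module on $Z$, multiplication by $I$ lowers the (increasing) Hodge filtration \cite[3.2.6]{Sa1}. So its filtered de Rham complex is a filtered $\Rc$-module, and we get a functor $\DR:D^b\MHM(Z)\to\DF(\Rc)$. We call a complex of $\Oc_Z$-modules \emph{coherent} if its cohomology sheaves are. The complexes $\Gr^i\DR(M)$ are coherent, and almost all of them are acyclic.

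Suppose that a finite map $f:Z'\to Z$ is induced by a projection $Y'=Y\times Y''\to Y$. For a mixed Hodge module $N$ on $Z'$, the direct image of the relative de Rham complex is strict, and its only cohomology is $f_*N$, in the top degree. This gives a filtered quasi-isomorphism
\begin{equation}\label{eq:push}
f_*\DR(N)\to\DR(f_*N),
\end{equation}
which is an actual map of complexes, natural in $N$ and transitive in $f$.

\subsection{Eigenvalues of a finite self-map}
Let $(Z,s)$ be a germ of a complex space with maximal ideal $\mf m$. Let $\phi$ be a finite self-map whose eigenvalues on $\mf m/\mf m^2$ have modulus at most $1$. Let $\Kc$ be a coherent complex that is bounded above, with a morphism $T:\Kc\to\phi_*\Kc$ in the derived category. We write $\varrho(\Kc)$ for the supremum of the spectral radii of $T$ on the spaces $H^k(\Kc_s)/\mf mH^k(\Kc_s)$. If $\Kc$ is bounded and comes with a morphism $U:\phi_*\Kc\to\Kc$, then Grothendieck duality gives $\DD U:\DD\Kc\to\phi_*\DD\Kc$, and we put $\varrho^*(\Kc):=\varrho(\DD\Kc)$.

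\begin{lemma}\label{lem:rho}
(a) The number $\varrho$ of a module does not increase on passing to a $T$-stable subquotient. In a $T$-equivariant triangle, $\varrho$ of one term is at most the maximum for the other two.

(b) $\varrho(\Kc)$ is the supremum of the spectral radii of $T$ on the spaces $H^k(\Kc\otimes^L\CC_s)$. In particular, $\varrho$ is submultiplicative for $\otimes^L$, and $\varrho^*(\Kc)$ is the supremum of the spectral radii of $U$ on the spaces $\Ext^k(\CC_s,\Kc)$.

(c) For the action of $\phi$ on $\Gr^i\Rc$ we have $\varrho(\Gr^i\Rc)\le 1$.
\end{lemma}
\begin{proof}
For a finitely generated module $N$, the space $\mf m^kN/\mf m^{k+1}N$ is a quotient of $(\mf m/\mf m^2)^{\otimes k}\otimes N/\mf mN$. So $T$ has spectral radius $\varrho(N)$ on $N/\mf m^kN$ for all $k\ge1$. If $N'\subset N$, then $N'/\mf mN'$ is a subquotient of some $N/\mf m^kN$ by the Artin-Rees lemma. This proves (a), without using that $\phi$ is finite.

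For (b), lift $T$ to a minimal free resolution. The cohomology modules are subquotients of its terms, which gives one inequality. The other follows for a module by applying (a) to its successive syzygies, and then for a complex by truncation. For (c) we may compute in a minimal ambient manifold, with an extension of $\phi$. This extension has the same differential at $s$ as $\phi$, and the terms of $\Gr^i\Rc$ are subquotients of the modules $\Omega_Y^k$.
\end{proof}

\begin{lemma}\label{lem:cone}
Assume that $\phi$ is the identity on a smooth subgerm $S\subset Z$ and preserves the fibers of a retraction $Z\to S$. Let $\Kc$ and $\Kc'$ be bounded coherent complexes, each with operators $T,U$ such that $UT=1$. Let $u:\Kc\to\Kc'$ commute with $T$ and $U$ and be an isomorphism off $S$. If
\[
\max\big(\varrho(\Kc),\varrho(\Kc')\big)\cdot\max\big(\varrho^*(\Kc),\varrho^*(\Kc')\big)<1,
\]
then $u$ is an isomorphism at $s$.
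\end{lemma}
\begin{proof}
Coordinates of $S$ at $s$ pull back to $\phi$-invariant functions. Tensor $u$ with their Koszul complex and extend $T$ and $U$ to the cone. The cohomology $H$ of this cone is finite dimensional. The long exact sequence shows that $UT$ is unipotent on $H$, so $\det T\cdot\det U=1$. By Lemma \ref{lem:rho}, the eigenvalues of $T$ on $H$ are bounded by the first maximum, and those of $U$, which are those of $\DD U$ on the dual of $H$, by the second. Hence $H=0$, and Nakayama's lemma finishes the proof.
\end{proof}

\section{Weighted complexes on a Shimura variety}

Let $\Gc$ be a connected semisimple $\QQ$-group without compact $\QQ$-factors, put $G=\Gc(\RR)^\circ$, and assume that $D=G/K$ is a hermitian domain of complex dimension $n$. (A compact center, as allowed in \cite{Lo2}, plays no role.) A \emph{level} is a neat arithmetic group $\G\subset G\cap\Gc(\QQ)$. We write $j:X=\G\bs D\subset X^*$ for the Baily-Borel compactification. A $\QQ$-representation $E$ of $\Gc$, together with a $G$-invariant polarizable variation of Hodge structure of weight $w$ on $D\times E$, defines a \emph{locally homogeneous} variation $\EE$ on $X$, with flat bundle $(\Ec,\nabla)$. A representation of $K$ defines a hermitian holomorphic bundle $\Vc$ on $X$, an \emph{automorphic vector bundle}. The canonical bundle of $X$ extends to an ample line bundle $\omega$ on $X^*$.

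Let $\Delta$ be the set of simple $\QQ$-roots. Each $\alpha\in\Delta$ defines a conjugacy class of maximal $\QQ$-parabolic subgroups $P$. Let $N$ be the unipotent radical of $P$, $\mf u$ the center of its Lie algebra $\mf n$, and $\mf v=\mf n/\mf u$. A rational Levi subgroup has a central cocharacter $\lambda_P$ of weight $2$ on $\mf u$ and weight $1$ on $\mf v$. Put
\[
d_\alpha=\dim\mf u+\tfrac12\dim\mf v,\qquad \tau_\alpha=2\dim\mf u+\tfrac12\dim\mf v .
\]
Choose a smooth function $r_\alpha\ge1$ on $X$, with $d\log r_\alpha$ bounded, which on every Siegel set is comparable to $(a^\alpha)^{1/\langle\alpha,\lambda_P\rangle}$, where $a$ is the split torus coordinate (see \cite[\S2]{Fr}). On a modular curve this is $\sqrt y$. For $t\in\RR^\Delta$ put $r^t=\prod_\alpha r_\alpha^{t_\alpha}$ and $t^\pm=t\pm(\eps,\dots,\eps)$, with $\eps>0$ sufficiently small.

The parabolic subgroup $P$ of a boundary stratum $S$ is an intersection of maximal ones. Their types make up a subset $I(S)\subset\Delta$, the \emph{type} of $S$, which has at most one element in each $\QQ$-simple factor. We let $\lambda_P$ be the product of their cocharacters. The complex codimension of $S$ is $d_S=\sum_{\alpha\in I(S)}d_\alpha$, and we put
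\[
t_S=\textstyle\sum_{\alpha\in I(S)}t_\alpha,\qquad b_S=d_S-t_S .
\]

Let $1\le p<\infty$. We write $\Ls^{(p)}_t(\EE)$ for the complex of sheaves on $X^*$ of $\EE_\CC$-valued forms $f$ on $X$ such that, locally on $X^*$, both $f$ and the distribution $\nabla f$ lie in $L_p$ after multiplication by $r^{\,t-(1-2/p)d}$. It is filtered by Hodge type. The complex $\Ls^{(p)}_t(\Vc)$ is defined in the same way with $\Vc$-valued $(0,\bullet)$-forms and $\db$. We omit $p$ when $p=2$, so that $\Ls_0$ is the ordinary $L_2$-complex.

On the algebraic side, let $M_t=M_t(\EE)$ be the extension of $\EE$ that satisfies \eqref{eq:trunc} with $a_S=w+b_S$. We say that $t$ is \emph{critical} (for $\EE$ and $\G$) if some $i_S^!M_t$ has a constituent of weight exactly $w+b_S$. Equivalently, $M_t=M_{t^+}\to M_{t^-}$ is not an isomorphism. This can only happen if some $t_S$ is an integer. As $\G$ varies, all these objects form Hecke systems, in the sense explained in \S\ref{ss:hecke}.

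\begin{theorem}\label{thm:main}
Let $t\in\RR^\Delta$ and $1\le p<\infty$. The identity of $\EE$ extends uniquely to a morphism of Hecke systems of filtered complexes
\[
u_t:\DR(M_t)\to\Ls^{(p)}_t(\EE).
\]
At any given level the following holds.
\begin{enumerate}
\item[(i)] If $t$ is not critical, then $u_t$ is a filtered quasi-isomorphism. In particular, the spectral sequence of the filtered complex of global weighted $L_p$-forms degenerates at $E_1$ and abuts to the Hodge filtration of the mixed Hodge structure $H^\bullet(X^*,M_t)$.
\item[(ii)] If $t$ is critical, then $\Gr\Ls^{(p)}_t(\EE)$ is not coherent, so that $\Ls^{(p)}_t(\EE)$ represents no complex of mixed Hodge modules.
\item[(iii)] If $|t_S|<1$ for all $S$, then $t$ is not critical and $M_t$ is the intersection complex of $\EE$.
\end{enumerate}
\end{theorem}

For example, the unweighted $L_p$-complex has $b_S=2d_S/p$. For $\EE=\QQ$ and $p>2n$ the theorem describes the Hodge filtration of the weightless complex of \cite{NV}, whose cohomology is that of the reductive Borel-Serre compactification.

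Now let $\Vc$ be an irreducible automorphic vector bundle. For a large integer $k$, the highest weight of $\Vc\otimes\omega^{k-1}$ is dominant for $G$. This bundle is then the last nonzero step $F^i\Ec_0$ of the Hodge filtration attached to an irreducible complex representation $E_0$. Adjoining a compact central torus to $\Gc$ produces a Shimura datum of weight zero to which $E_0$ extends. So $\EE_0$ is cut out from some $\EE$ as above by an idempotent of $\End(\EE)\otimes\CC$, and $\DR(M_t(\EE_0))$ makes sense. We define
\[
\IC^\pm(\Vc):=\omega^{-k}\otimes \Gr^{n+i}\DR\big(M_{(-k\tau)^\pm}(\EE_0)\big)[n].
\]
These are bounded complexes of algebraic coherent sheaves on $X^*$, and there is a natural map $\IC^+(\Vc)\to\IC^-(\Vc)$.

\begin{theorem}\label{thm:coh}
We have $\IC^\pm(\Vc)\cong\Ls_{0^\pm}(\Vc)$, so these complexes do not depend on $k$. Moreover:
\begin{enumerate}
\item[(i)] The space of square integrable harmonic $\Vc$-valued $(0,q)$-forms is naturally isomorphic to the image of $H^q(X^*,\IC^+(\Vc))\to H^q(X^*,\IC^-(\Vc))$.
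\item[(ii)] The $L_2$-Dolbeault complex $\Ls_0(\Vc)$ is coherent if and only if $\IC^+(\Vc)\to\IC^-(\Vc)$ is an isomorphism, and it then represents both.
\item[(iii)] The condition in (ii) holds if $\Vc$ has regular infinitesimal character.
\end{enumerate}
\end{theorem}

The condition in (ii) can fail: in weight one on a noncompact modular curve, $\IC^+$ is the sheaf of cusp forms and $\IC^-$ that of all modular forms. We do not translate it into a condition on highest weights in the singular case.

We take $p=2$ until the end of the proof of Theorem \ref{thm:main}.

\subsection{Hecke systems}\label{ss:hecke}
The levels form a countable category, in which a morphism $\G'\to\G$ is a coset $\G g$ with $g\in G\cap\Gc(\QQ)$ and $g\G'g^{-1}\subset\G$. It induces a finite map $f:X^*_{\G'}\to X^*_\G$ that preserves the types of the strata. A level is contained in only finitely many levels \cite{Wa}, and so there are only finitely many morphisms between two levels. Embed $X_\G^*$ in a projective space $\mathbb P_\G$ by the least very ample power of $\omega$, and put $Y_\G=\prod_{\G_1\supset\G}\mathbb P_{\G_1}$. The embeddings $X_\G^*\subset Y_\G$ are functorial, with projections as transition maps. We use them to define $\Rc$.

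A \emph{Hecke system} of complexes (of $\Oc$-modules, filtered $\Rc$-modules or mixed Hodge modules) is a family $\Kc_\G$ with homotopy coherent pull-back maps $T_f:\Kc_\G\to f_*\Kc_{\G'}$, such that $T_f$ identifies the two complexes wherever $f$ is a local isomorphism. Here derived categories are taken as $\infty$-categories. For modules this amounts to an object of the derived category of sheaves on the diagram of the $X_\G^*$. As for a simplicial space,
\begin{equation}\label{eq:tot}
\RHom(\Kc,\Kc')=\operatorname{Tot}\prod_{\G_0\to\dots\to\G_k}\RHom(\Kc_{\G_k},f_*\Kc'_{\G_0}),
\end{equation}
where $f$ is the composite of the chain.

The complexes $\Ls_t$ are Hecke systems for the pull-back of forms. The conditions \eqref{eq:trunc} are preserved by $f_*$ and are local for the \'etale topology. Since restriction to $X$ is fully faithful on the objects that satisfy them, the Hecke system $\EE$ extends uniquely to a Hecke system $M_t$. By \eqref{eq:push}, $\DR(M_t)$ is one as well.

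These systems satisfy \emph{descent}: if $\G'$ is normal in $\G$, then $T_f$ identifies $\Kc_\G$ with the $\G/\G'$-invariants of $f_*\Kc_{\G'}$. (For $M_t$ it suffices to see this over $X$.) For any $f$, averaging over the group of a Galois cover that dominates $f$ then gives a left inverse of $T_f$. Near a stratum $S$, the complex $f_*\Kc_{\G'}$ is a direct sum indexed by the strata over $S$. Restrict the left inverse to one summand and multiply by the ratio of the global and the local degree. The result is a left inverse of the corresponding component of $T_f$, which we call the \emph{trace}. Morphisms of Hecke systems commute with traces. On forms, the trace is the average over the fibers.

\subsection{A review of the boundary}
We refer to \cite{AMRT} for the following. Let $S$ be a boundary stratum with parabolic subgroup $P$. Up to isogeny, $P/N$ is a product $AL^\ell L^h$. Here $A$ is the $\QQ$-split center, $L^h$ is a group of the same kind as $G$ whose domain $D_P$ covers $S$, and the symmetric space of $AL^\ell$ is an open cone $C\subset\mf u$. The Siegel domain realization makes $D$ a principal $N$-bundle over $C\times D_P$, and the projection $\pi_P:D\to D_P$ is holomorphic. The inclusion of $S$ extends to a finite map $\iota:S^*\to X^*$.

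Near $S$, dividing by $\G$ is the same as dividing by $\G_P=\G\cap P$, and $\pi_P$ induces a retraction $\pi_S$ onto $S$. A point $s\in S$ has a basis of \emph{standard neighborhoods} $\Omega$, defined by the product of a core in $C$ and a ball in $D_P$. The set $\Omega\cap X$ is covered by finitely many Siegel sets for minimal parabolic subgroups of $P$.

We recall the local Hecke operators of \cite{Lo1}. Throughout, $m>1$ is an integer with $m-1$ sufficiently divisible, in a sense that depends on the finitely many levels and strata under consideration. Put $g=\lambda_P(m)$. For a rational $\gamma\in P$, the commutator $g\gamma g^{-1}\gamma^{-1}$ lies in $N$, depends polynomially on $m$ and is trivial for $m=1$. So it lies in any given arithmetic subgroup of $N$, and in particular $g\G_Pg^{-1}\subset\G_P$. The level $\G'=\G\cap g^{-1}\G g$ has two maps $f_1,f_2$ to $\G$, given by $1$ and $g$. Since $\G'_P=\G_P$, the map $f_1$ is an isomorphism near the stratum defined by $P$. So
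\[
\phi=f_2f_1^{-1}
\]
is a finite self-map of the germ of $X^*$ along $S$. It has degree $m^{2d_S}$, is the identity on $S$ and preserves the fibers of $\pi_S$. It acts on $C$ as multiplication by $m^2$, so the $\phi^k(\Omega)$ decrease to $\Omega\cap S$. By the Cauchy estimates, its eigenvalues on $\mf m_s/\mf m_s^2$ have modulus at most $1$. A Hecke system has near $S$ an operator $T:\Kc\to\phi_*\Kc$ and, if it satisfies descent, a trace $U$ with $UT=1$. For coherent systems we write $\varrho_s$ and $\varrho_s^*$ for the resulting numbers at $s\in S$.

The space $X^*$ has partitions of unity with bounded differentials \cite[(4.4)]{Zu2}. So our sheaves of forms are fine. It also follows that for open sets $W'\Subset W$ in $X^*$, the metric $\eps$-neighborhood of $W'\cap X$ lies in $W$ when $\eps$ is small. By the Cauchy estimates, holomorphic functions on $X^*$ then have locally bounded derivatives of all orders. Hence $\Ls_t(\EE)$ is a filtered $\Rc$-module.

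Let $\Ss_t\subset\Ls_t$ consist of the smooth forms all of whose covariant derivatives satisfy the integrability condition. The next lemma is a local form of Borel's regularization \cite{Bo}.

\begin{lemma}\label{lem:reg}
For every $\eps>0$ there are $G$-invariant operators $h$ and $\mathsf R$ on the $\Vc$-valued $(0,\bullet)$-forms on $D$ with $1-\mathsf R=\db h+h\db$. Their kernels are supported within distance $\eps$ of the diagonal, that of $h$ is integrable and that of $\mathsf R$ is smooth. The inclusion $\Ss_t(\Vc)\subset\Ls_t(\Vc)$ is a quasi-isomorphism, and $\Ss_t(\EE)\subset\Ls_t(\EE)$ is a filtered one. If $\Vc^{i,k}$ denotes the automorphic vector bundle $H^k(\Gr^i\Omega_X^\bullet(\Ec))$, then
\begin{equation}\label{eq:gr}
\Gr^i\Ls_t(\EE)\cong\textstyle\bigoplus_k\Ls_t(\Vc^{i,k})[-k]
\end{equation}
as Hecke systems, compatibly with changes of $t$.
\end{lemma}
\begin{proof}
Take an even function $\chi$ with $\chi(0)=1$ whose Fourier transform is smooth and has small support, and put $\psi(x)=(1-\chi(x))/x^2$. Let $\Box$ be the Laplacian. By finite propagation speed, $\mathsf R=\chi(\sqrt\Box)$ and $h=\db^*\psi(\sqrt\Box)$ have the stated properties; note that $h$ has order $-1$. These operators are bounded for all our norms and can be applied to a given germ once $\eps$ is small. Since $h$ preserves $\Ss_t$ and $\mathsf R$ maps $\Ls_t$ to $\Ss_t$, the quotient $\Ls_t/\Ss_t$ is acyclic.

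For $\EE$ use, in place of $\db$, the component $\nabla''$ of $\nabla$ that preserves the Hodge type. Then $h$ and $\mathsf R$ preserve the type, and the K\"ahler identities \cite[\S2]{Zu1} give $\nabla h+h\nabla=\nabla''h+h\nabla''=1-\mathsf R$. So the same argument applies to each $F^i$. Finally, $\Gr^i\Ss_t(\EE)$ is the Dolbeault complex $\Ss_t$ of $\Gr^i\Omega_X^\bullet(\Ec)$. The latter comes from a complex of representations of $K$, which is the sum of its cohomology and a contractible complex.
\end{proof}

The same argument shows that it makes no difference to use only smooth forms in the definition of $\Ls_t$, as is done in \cite{Lo2}.

Let $\varpi:\overline X\to X^*$ be a smooth projective toroidal compactification with normal crossing boundary. Let $\Vc^{\rm can}$ be Mumford's extension of $\Vc$ \cite{Mu} and $\Vc^{\rm sub}$ its subsheaf of sections that vanish on the boundary. We call $\varpi_*\Vc^{\rm sub}$ a \emph{cusp sheaf}. It is coherent and torsion free.

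\begin{lemma}\label{lem:cusp}
(a) A local generator of $\omega$ has norm comparable to $r^\tau$. Hence $\Ls_t(\Vc\otimes\omega^k)=\Ls_{t+k\tau}(\Vc)\otimes\omega^k$.

(b) For all large real $k$, the complex $\Ls_{k\tau}(\Vc)$ resolves $\varpi_*\Vc^{\rm sub}$.

(c) The cohomology sheaves of $\Gr\DR(j_!\EE)$ and of $\DD\Gr\DR(j_*\EE)$ are cusp sheaves.
\end{lemma}
\begin{proof}
(a) Near $s\in S$, the bundle $\omega$ is generated by the holomorphic volume element $e$ of the Siegel domain coordinates \cite[3.4]{Mu}. Over a compact subset of $D_P$, a Siegel set is, up to compact factors, an orbit of the semigroup generated by the $\lambda_{P'}(x)$ with $x\ge1$. Here $P'$ runs over the standard maximal parabolic subgroups with $D_P\subset\overline{D_{P'}}$. If $P'$ has type $\beta$, then $\lambda_{P'}(x)$ is an isometry that multiplies $e$ by $x^{\tau_\beta}$.

(b) Let $W\subset X^*$ be a small Stein open set. Then $W\cap X$ admits a complete K\"ahler metric. The curvature of $\omega$ is a positive multiple of the invariant K\"ahler form. So for large $k$, the bundle $\Vc\otimes\omega^{-1}$ with its metric multiplied by $|e|^{2k}$ is uniformly Nakano positive. Demailly's theorem \cite[4.1]{Dem} then solves the $\db$-equation in $L_2$ for $(n,q)$-forms with values in this bundle when $q>0$. So $\Ls_{k\tau}(\Vc)$ has no higher cohomology.

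In a chart of $\overline X$ with boundary $z_1\cdots z_l=0$, put $\Lambda=-\log|z_1\cdots z_l|$. The metric of $\Vc$ in a frame of $\Vc^{\rm can}$ and its inverse are bounded by powers of $\Lambda$ \cite{Mu}, and $|e|$ lies between two positive powers of $\Lambda$. The form $e$ generates the logarithmic $n$-forms, and the volume form is a constant times $|e|^{-2}e\wedge\bar e$. So for large $k$, a holomorphic section is square integrable for the weight $|e|^{2k}$ if and only if its coefficients are divisible by $z_1\cdots z_l$.

(c) The Deligne extension of $\Ec$ is its canonical extension. The logarithmic description of direct images \cite[3.11]{Sa2} therefore gives
\[
\Gr^i\DR(j_*\EE)=\textstyle\bigoplus_kR\varpi_*(\Vc^{i,k})^{\rm can}[-k],
\]
and the same formula for $j_!$ with the subcanonical extensions. The dual of $R\varpi_*\Vc^{\rm can}$ is $R\varpi_*(\Vc^\vee\otimes\omega)^{\rm sub}[n]$. It remains to recall that $R^q\varpi_*\Vc^{\rm sub}=0$ for $q>0$ \cite{La}. (Indeed, for irreducible $\Vc$ the complex $\omega^k\otimes R\varpi_*\Vc^{\rm sub}$ is the lowest Hodge piece of $j_!\EE_0[n]$, which lies in perverse degrees $\le0$.)
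\end{proof}

\subsection{Variation of the weight}

\begin{lemma}\label{lem:wall}
Fix $\alpha\in\Delta$ and the coordinates $t_\beta$ for $\beta\neq\alpha$. Write $\Ls(x)$ for $\Ls_t(\Vc)$ with $t_\alpha=x$.

(a) If $[x,x']$ contains no integer, then $\Ls(x')\subset\Ls(x)$ is a quasi-isomorphism.

(b) For $c\in\ZZ$, put $\Bc=\Ls(c-\eps)/\Ls(c+\eps)$ and $\Bc'=\Ls(c)/\Ls(c+\eps)$. If $\Bc$ is acyclic at a point $s$, then so is $\Bc'$.

(c) Let $s$ lie in a stratum of type $\{\alpha\}$. If $\Bc$ is coherent near $s$ and is not acyclic at $s$, then $\Bc'$ is not coherent near $s$.
\end{lemma}
\begin{proof}
We compute $\Ls(x)/\Ls(x')$ for $0<x'-x\le1$.

\emph{Collars.} Let $P$ be maximal of type $\alpha$. Then $\G_PN\bs D$ is a Riemannian product $\RR_{>0}\times X_L$, and $\lambda_P$ acts by multiplication on the first coordinate $r_0$. The space $X_L$ is finitely covered by a product $X^\ell\times X^h$ of arithmetic quotients for $L^\ell$ and $L^h$. Its simple roots are the $\beta\neq\alpha$, and we write $r_\beta$ also for the corresponding functions on $X_L$. On Siegel sets for minimal parabolic subgroups of $P$, the function $r_\alpha$ is comparable to $r_P:=r_0\rho$, where $\rho$ is a monomial in these $r_\beta$.

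The closed Borel-Serre face of $P$ is compact and embedded \cite{BS}. So for large $R$, the set $\G_P\bs\{r_P>R\}$ embeds in $X$ as a collar of that face. The collars for the $\G$-classes of $P$ are disjoint, and $r_\alpha$ is bounded outside them. The Borel-Serre compactification maps continuously onto $X^*$, and on the face of $P$ this map is induced by $\pi_P$ and $\iota$ \cite{Zu3}. It follows that
\[
\Ls(x)/\Ls(x')=\textstyle\bigoplus_P\iota_*\Qc_P ,
\]
where $\Qc_P$ is the sheafification of the presheaf on $S^*$ that assigns to $W$ the corresponding quotient of spaces of forms on $\G_P\bs\{r_P>R\}\cap\pi_P^{-1}W$. A cutoff in $r_P$ shows that this quotient does not depend on $R$.

\emph{Nonconstant terms.} Let $\Pi$ be the average over $(\G\cap N)\bs N$. View forms as functions on $G$. The left derivative at $y\in G$ along $\xi\in\mf n$ is the right derivative along $\operatorname{Ad}(y^{-1})\xi$. On a Siegel set this vector is $O(r_P^{-1})$, because every root in $\mf n$ involves $\alpha$. By the Poincar\'e inequality on $(\G\cap N)\bs N$, the norm of $r_P(f-\Pi f)$ on an $N$-orbit is therefore bounded by a constant times the norms of $f$ and its first covariant derivative.

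This has two consequences. First, the operators of Lemma \ref{lem:reg} commute with $\Pi$, and $\mathsf R$ maps the kernel of $\Pi$ in $\Ls(x)$ to $\Ls(x')$. So the kernel of $\Pi$ in $\Qc_P$ is acyclic. Second, for a holomorphic germ $\varphi$ on $X^*$ we have $\varphi-\Pi\varphi=O(r_P^{-1})$. Being holomorphic and $N$-invariant, $\Pi\varphi$ is constant on the fibers of $\pi_P$, and letting $r_P\to\infty$ gives $\Pi\varphi=\pi_P^*\iota^*\varphi$. So $\Oc_{X^*}$ acts on $\iota_*\Qc_P$ through $\Oc_{S^*}$.

\emph{Constant terms} (compare \cite{HZ1}). The group $P$ acts transitively on $D$. Let $K_P$ be the stabilizer of a base point, $V$ the fiber of $\Vc$ there, and $\mf s\subset\operatorname{Lie}(P)_\CC$ the isotropy algebra of that point in the compact dual. The Dolbeault complex is the relative Lie algebra complex $C^\bullet(\mf s,K_P;C^\infty(P)\otimes V)$. A translation by an element of $\sqrt{-1}\mf u$ moves the base point to the vertex of its fiber over $D_P$, which is fixed by $AL^\ell$. This shows that $\mf s=\mf s_0\ltimes\mf v^-$. Here $\mf v^-=\mf s\cap\mf n_\CC$, and $\mf s_0$ contains $\operatorname{Lie}(K_P)$ and maps isomorphically onto $(\mf a\oplus\mf l^\ell)_\CC\oplus\mf q^h$, with $\mf q^h$ the isotropy algebra for $D_P$. So the $N$-invariant forms make up the total complex of
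\[
C^\bullet\big(\mf s_0,K_P;C^\infty(P/N)\otimes C^\bullet(\mf v^-,V)\big).
\]
This is a de Rham complex along $\RR_{>0}\times X^\ell$ and a Dolbeault complex along $X^h$.

The action of $\mf a$ splits $C^\bullet(\mf v^-,V)$ into finitely many summands. The coefficient bundles of a summand are pulled back from $X_L$, with the norm multiplied by an integral power $r_0^l$. The $N$-orbits have volume proportional to $r_0^{-2d_\alpha}$. We index the summand by $c=d_\alpha-l$. Now replace the coordinate $\log r_0$ by $y=\log r_P$. This is a diffeomorphism over $X_L$, so it preserves the complex, and it is a quasi-isometry since $d\log\rho$ is bounded. The summand becomes the $L_2$ de Rham complex of a half line, with weight $e^{(x-c)y}$, and with values in a complex $B_c$ that does not depend on $x$. This $B_c$ is the $L_2$-complex of the above mixed kind on the part of $X_L$ over $W$, with weight $\rho^c\prod_{\beta\ne\alpha}r_\beta^{t_\beta}$. With the graph norm it is a complex of Hilbert spaces.

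\emph{The half line.} Let $\ell^2_\kappa(B)$ be the space of sequences $(v_k)_{k\ge0}$ in $B$ for which $(e^{\kappa k}\|v_k\|)$ is square summable. Let $\mathsf C_\kappa(B)$ be the total complex of
\[
\delta:\ell^2_\kappa(B)\to\ell^2_\kappa(B),\qquad (\delta v)_k=v_{k+1}-v_k .
\]
Subdivide the half line into unit intervals. Smoothed integration over the cells and interpolation are homotopy inverse maps between the de Rham complex and the cellular complex. These maps and the homotopies act in $y$ only, have bounded propagation and do not depend on the weight. So $\Qc_P$ is quasi-isomorphic, $\Oc_{S^*}$-linearly, to the sheafification of
\[
\textstyle\bigoplus_c\mathsf C_{x-c}(B_c)/\mathsf C_{x'-c}(B_c).
\]
The map $\delta$ is bijective for $\kappa>0$, and it is surjective with kernel $B$ for $\kappa<0$. This proves (a). It also identifies $\Bc$ with $\bigoplus_P\iota_*B_c$ and $\Bc'$ with $\bigoplus_P\iota_*\mathsf C_0(B_c)$.

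For (b), write the stalk of $\bigoplus_P\iota_*B_c$ as a countable direct limit of complexes of Hilbert spaces $B^{(k)}$, and suppose that it is acyclic. By Baire's theorem and the open mapping theorem, there is for each $k$ a $k'$ such that every cocycle of $B^{(k)}$ has a primitive in $B^{(k')}$ of norm at most a constant times its own. So $\varinjlim\ell_0^2(B^{(k)})$ is acyclic, and so is the stalk of $\Bc'$.

For (c), tensor the $B^{(k)}$ with the Koszul complex of coordinates on the stratum at $s$. The limit then has nonzero finite dimensional cohomology $H$. By the same two theorems, the map from the cocycles of $B^{(k)}$ to $H$ is continuous. So $\ell^2_0(H)$ is a $\delta$-equivariant direct summand of the cohomology of $\varinjlim\ell^2_0(B^{(k)})$. The image of $\delta$ on $\ell^2_0(H)$ is not closed, so its cokernel is infinite dimensional. The Koszul cohomology of $\Bc'$ at $s$ is therefore infinite dimensional, and $\Bc'$ is not coherent.
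\end{proof}

\begin{proposition}\label{prop:coherent}
If no $t_\alpha$ is an integer, then $\Ls_t(\Vc)$ is coherent.
\end{proposition}
\begin{proof}
We use induction on $n$, and the following result (\cite[\S\S3--4]{Zu2}, see also \cite{Na1}). On an arithmetic locally symmetric space, the $L_2$-cohomology of an algebraic local system, weighted by a monomial in the $r_\beta$, is finite dimensional provided that each exponent avoids a discrete set.

We claim that the sheafification of $B_c$ is coherent if each $t_\beta$ with $\beta\ne\alpha$ avoids a countable set. We may pass to the finite cover $X^\ell\times X^h$, because $B_c$ is a direct summand of the complex on that cover. Filter $C^\bullet(\mf v^-,V)$ by degree and then by composition series. The off-diagonal terms of the differential are homogeneous of order zero, and hence bounded. So $B_c$ gets a finite filtration whose quotients are Hilbert tensor products of a weighted $L_2$ de Rham complex of $X^\ell$ and a weighted $L_2$-Dolbeault complex of $X^h$. The first factor has finite dimensional cohomology, and so is homotopy equivalent to it by bounded operators. The second is coherent by induction. This proves the claim.

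By Lemma \ref{lem:wall}(a) we may assume that the coordinates of $t$ avoid the integers and all these countable sets. Choose a large $k$ such that $k\tau$ has the same property. The complex $\Ls_{k\tau}(\Vc)$ is coherent by Lemma \ref{lem:cusp}. Pass from $k\tau$ to $t$ one coordinate at a time. The complex changes only when we cross an integer, and then by a coherent cone.
\end{proof}

\subsection{Eigenvalues of the local Hecke operators}
Let $s$ be a point of a boundary stratum $S$, and let $j_S$ denote the inclusion of the complement of $S$ in a neighborhood of $S$. Put
\[
\Qc=j_{S*}j_S^*\Ls_t(\Vc)/\Ls_t(\Vc).
\]
Since our sheaves are fine, $\Qc[-1]$ is the local cohomology complex of $\Ls_t(\Vc)$ along $S$.

\begin{lemma}\label{lem:series}
(a) Let $\mu$ be a square matrix over $\Oc_{X^*,s}$ such that $\mu(s)$ has spectral radius less than $m^{b_S}$. Then $x\mapsto x-U(\mu x)$ is bijective on vectors with entries in $\Qc_s$.

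(b) If $\Ls_t(\Vc)$ is coherent, then $\varrho_s(\Ls_t(\Vc))\le m^{b_S}$ and $\varrho^*_s(\Ls_t(\Vc))\le m^{-b_S}$.
\end{lemma}
\begin{proof}
On a standard neighborhood $\Omega$, the function $r^t\circ\phi^k$ is comparable to $m^{kt_S}r^t$, uniformly in $k$. Indeed, modulo $\G\cap N$ the powers of $g$ move a Siegel set within a fixed Siegel set, and they multiply its torus coordinate by $g^k$. Over $X$, the map $\phi^k$ is a locally isometric covering of its image, of degree $m^{2kd_S}$. So in the weighted graph norms on $\Omega$ and $\phi^k(\Omega)$,
\begin{equation}\label{eq:norms}
\|T^k\|=O(m^{kb_S}),\qquad \|U^k\|=O(m^{-kb_S}).
\end{equation}

(a) Put $\theta x=U(\mu x)$. For a suitable norm on vectors and small $\Omega$ we have $\sup_\Omega\|\mu\|<m^{b_S}$. The operator $\theta^k$ is multiplication by a product of $k$ matrices $\mu\circ\phi^i$, followed by $U^k$. So $\sum_k\|\theta^k\|<\infty$.

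Let $\chi$ be a cutoff function with bounded differential and compact support in $\Omega$, which equals $1$ near $s$ and is a pull-back under $\pi_S$ near $S$. If $y$ is a section over $\Omega\ssm S$, then $\theta^k(\chi y)$ is supported in $\phi^k(\Omega)$. So $\sum_k\theta^k(\chi y)$ is locally finite off $S$, and $1-\theta$ maps it to $\chi y$. This proves surjectivity. Suppose next that $(1-\theta)x$ lies in $\Ls_t(\Vc)$ near $s$, and shrink $\Omega$ accordingly. Since $\theta$ commutes with $\chi$ near $S$, the section $y=(1-\theta)(\chi x)$ has finite norm. Then so has $\chi x=\sum_k\theta^ky$. This proves injectivity.

(b) By \eqref{eq:norms}, $T-z$ is bijective on the stalk of $\Ls_t(\Vc)$ for $|z|>m^{b_S}$. So $z$ is not an eigenvalue on a finite dimensional quotient of its cohomology. Next, $\Ext^k(\CC_s,\Ls_t(\Vc))=\Ext^{k-1}(\CC_s,\Qc)$. Compute this with a minimal free resolution of $\CC_s$. By Lemma \ref{lem:rho}(b), $\phi$ acts on that resolution by matrices of spectral radius at most $1$ at $s$. By (a), $1-zU$ is then bijective on these groups for $|z|<m^{b_S}$.
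\end{proof}

\begin{proposition}\label{prop:criterion}
Let $t$ be arbitrary. If $\Ls_{t^+}(\Vc)\subset\Ls_{t^-}(\Vc)$ is a quasi-isomorphism, then so is $\Ls_{t^+}(\Vc)\subset\Ls_t(\Vc)$. Otherwise $\Ls_t(\Vc)$ is not coherent.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:wall}(a), for $t'$ near $t$ the complex $\Ls_{t'}(\Vc)$ depends up to quasi-isomorphism only on the signs $\sigma\in\{-,0,+\}^\Delta$ of $t'-t$. Denote it by $\Ls_\sigma$. The $\sigma$ without zeros are the vertices of a cube of coherent complexes. Suppose that all the edges of a face of this cube are quasi-isomorphisms at some point. Then Lemma \ref{lem:wall}(b) and induction on the number of zeros show that so are the inclusions between all the $\Ls_\sigma$ belonging to that face. So we are done if all edges are quasi-isomorphisms.

If not, let $S$ be a stratum of maximal dimension containing a point $s$ where some edge is not a quasi-isomorphism. Let $\alpha\in I(S)$ and let $\sigma$ be a vertex with $\sigma_\alpha=+$. Its orthant has $t$ in its closure and contains a $t'$ with $t'_S>t_S$. So Lemma \ref{lem:series}(b) gives $\varrho(\Ls_\sigma)<m^{b_S}$ and $\varrho^*(\Ls_\sigma)\le m^{-b_S}$ along $S$. If $\sigma_\alpha=-$, the same holds with the second inequality strict instead of the first. By Lemma \ref{lem:cone}, every edge that does not change $\sigma_\alpha$ is a quasi-isomorphism near $s$.

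This forces $I(S)=\{\alpha\}$, and it shows that $\Ls_{t^+}(\Vc)\subset\Ls_{t^-}(\Vc)$ is not a quasi-isomorphism at $s$. The first paragraph, applied to the faces $\sigma_\alpha=\pm$, identifies this inclusion near $s$ with $\Ls(t_\alpha+\eps)\subset\Ls(t_\alpha-\eps)$. So $t_\alpha\in\ZZ$, and Lemma \ref{lem:wall}(c) shows that $\Ls_t(\Vc)$ is not coherent.
\end{proof}

We turn to the Hodge modules. We need the following theorem of Looijenga and Rapoport (\cite{LR}, see also \cite[\S2]{BW}). The cohomology of $i_S^*j_*\EE$ is a local system with fiber $H^\bullet(\G^\ell,H^\bullet(\mf n,E))$, where $\G^\ell$ is the part of the image of $\G_P$ in $P/N$ that acts trivially on $D_P$. The Hecke action of $AL^h$ on it comes from the algebraic action on $H^\bullet(\mf n,E)$, and \emph{$T$ acts on a constituent of weight $w+l$ as multiplication by $m^l$}. A polarizable complex variation on an irreducible local system is unique up to a shift of the bigrading \cite[1.13]{De}. So these constituents are locally homogeneous on a finite cover of $S$.

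\begin{proposition}\label{prop:hodge}
We have $\varrho_s(\Gr\DR(M_t))<m^{b_S}$ and $\varrho^*_s(\Gr\DR(M_t))\le m^{-b_S}$.
\end{proposition}
\begin{proof}
Consider a Hecke system $\WW$ of variations of weight $w+l$ on the strata of a given type, satisfying descent. Call it \emph{standard} if it is locally homogeneous on finite covers of these strata and if, in the direct limit over the levels, the rational points of $N$ act trivially, those of $L^h$ act through the homogeneous structure, and $\lambda_P(m)$ acts as $m^l$. Subquotients of standard systems are standard, and the constituents of $i_S^*j_*\EE$ are standard by the theorem just quoted.

Let $\WW$ be standard on a stratum $S'\ne S$ whose closure contains $S$. Each branch of $S'$ along $S$ is given by a parabolic subgroup $P'$ for which $D_P$ is a boundary component of $D_{P'}$. If $\lambda'$ is the cocharacter attached to $D_P$ as a boundary component of $D_{P'}$, then $\lambda_P=\lambda_{P'}\lambda'$, for compatible Levi subgroups. Hence
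\begin{enumerate}
\item[($*$)] on each branch, $T$ acts on $\WW$ as $m^l$ times the local Hecke operator of the pair $(S',\WW)$.
\end{enumerate}
The quoted theorem, applied on a finite cover of $S'$, now shows that the constituents of $i_S^*i_{S'*}\WW$ are standard. By induction along the construction \eqref{eq:step}, every $i_{S'}^*M_t$ and $i_{S'}^!M_t$ is a successive extension of shifted standard systems.

So near $s$, the system $M_t$ is a successive extension of shifts of systems $i_{S'!}\WW$ with $\WW$ standard, where we allow $(S',\WW)=(X,\EE)$. If $S'=S$, then $l<b_S$ by \eqref{eq:trunc}, and $\varrho_s=m^l$. If $S'\neq S$, then by Lemma \ref{lem:cusp}(c) the cohomology sheaves of $\Gr\DR(i_{S'!}\WW)$ embed in direct images of cusp sheaves on a finite cover of $S'^*$. These are torsion free, so $T$ is determined by its restriction to $S'$, where it is given by ($*$). On a cusp sheaf the local Hecke operator has $\varrho=0$, as we see by letting $k\to\infty$ in Lemmas \ref{lem:cusp}(b) and \ref{lem:series}(b). Lemma \ref{lem:rho} gives the first inequality.

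For the second, write $M_t$ as a successive extension of the $i_{S'*}i_{S'}^!M_t$, and so of shifts of systems $i_{S'*}\WW$. If $S'=S$, then $l\ge b_S$ and $U=T^{-1}=m^{-l}$. If $S'\ne S$, then Lemma \ref{lem:cusp}(c) applies to the dual complex. Over $S'$ the operator $U$ is a constant times the trace of a covering, so $\DD U$ is a constant times the pull-back. As before we get $\varrho_s^*=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:coh}}
The comparison map comes from the following extension property.

\begin{proposition}\label{prop:extend}
(a) Let $\Kc$ be a Hecke system of complexes of $\Oc$-modules that are coherent and bounded above. Assume that $\varrho_s(\Kc)<m^{b_S}$ at every level and every point $s$ of a boundary stratum $S$. Then restriction to $X$ does not change $\RHom(\Kc,\Ls_t(\Vc))$.

(b) Restriction to $X$ does not change $\RHom(\DR(M_t),\Ls_t(\EE))$, computed in Hecke systems of filtered $\Rc$-modules.
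\end{proposition}
\begin{proof}
(a) Add the boundary strata one type at a time. We must show that $\RHom(\Kc,\Qc)=0$, where $\Qc$ is formed along the strata of a given type. This complex only involves germs along these strata, and \eqref{eq:tot} expresses it by chains in the category of pairs $(\G,S)$. For a full subcategory $\mf K$ with finitely many objects, and hence finitely many morphisms, let $H_{\mf K}$ be the complex formed with the chains in $\mf K$. Our complex is the homotopy limit of a sequence of such $H_{\mf K}$. So it suffices to find for each $\mf K$ a finite $\mf K^+\supset\mf K$ for which $H_{\mf K^+}\to H_{\mf K}$ is zero on cohomology.

Choose $m$ adapted to $\mf K$. Our remark on commutators shows that $\G\mapsto\G\cap g^{-1}\G g$ defines a functor on $\mf K$ and that $f_1$ and $f_2$ are natural transformations. So $\phi$ is a self-map of the diagram of germs indexed by $\mf K$, and $T$ is a morphism of diagrams, both for $\Kc$ and for $\Qc$.

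The same is true for $U$ on $\Qc$. Indeed, after conjugation a morphism $f$ of $\mf K$ is given by an inclusion $\G_1\subset\G_2$. The fibers of $\phi$ over $X_{\G_i}$ are the coset spaces $g(\G_i\cap N)g^{-1}\bs(\G_i\cap N)$, which have $m^{2d_S}$ elements. We may assume that $m$ is prime to $[\G_2\cap N:\G_1\cap N]$. Then $f$ maps fibers onto fibers, and hence bijectively, so that $U$ commutes with $T_f$.

We thus have an endomorphism
\[
\Theta(x)=U\circ\phi_*x\circ T
\]
of $H_{\mf K}$. We claim that $1-\Theta$ is a quasi-isomorphism. It suffices to check this on each term of \eqref{eq:tot}, and so on the stalks of the complexes $R\mathcal Hom(\Kc_{\G_k},f_*\Qc_{\G_0})$. Take a minimal free resolution of the stalk of $\Kc_{\G_k}$ at $s$. By Lemma \ref{lem:rho}(b), $T$ is given in each degree by a matrix $\mu$ whose value at $s$ has spectral radius less than $m^{b_S}$. Each term of the stalk complex is then a finite sum of spaces of vectors with entries in a stalk of $\Qc_{\G_0}$, and $\Theta$ acts on these by $x\mapsto U(f^*\mu\cdot x)$. The claim follows from Lemma \ref{lem:series}(a).

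Now let $\mf K^+$ contain $\mf K$ and its image under the above functor. A class $x$ that comes from $H_{\mf K^+}$ commutes with $T_{f_1}$ and $T_{f_2}$, so that $\phi_*x\circ T=T\circ x$. Then $\Theta(x)=UTx=x$, and hence $x=0$.

(b) Put $\Ac=\DR(M_t)$ and $\bar\Ac=\Oc_{X^*}\otimes^L_\Rc\Ac$. We may replace the target by $\Gr^i\Ls_t(\EE)$, placed in filtration degree $i$, on which $\Rc$ acts through $\Oc_{X^*}$. By adjunction, the complex in question is then
\[
\RHom_\Oc\big(\bar\Ac/F^{i+1}\bar\Ac,\Gr^i\Ls_t(\EE)\big).
\]
The first argument is a direct limit of finite extensions of graded pieces of $\bar\Ac$. In view of \eqref{eq:gr}, it remains to see that each $\Gr^k\bar\Ac$ satisfies the hypotheses of (a).

We have $\Gr\bar\Ac=\Oc_{X^*}\otimes^L_{\Gr\Rc}\Gr\Ac$, so at each level $\Gr^k\bar\Ac=0$ for $k\ll0$. Filter $\Gr\Rc$ by the ideals $\bigoplus_{a'\ge a}\Gr^{a'}\Rc$. This exhibits $\Gr^k\Ac$ as a finite successive extension of the complexes
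\[
\Gr^a\Rc\otimes^L_\Oc\Gr^{k-a}\bar\Ac\qquad(a\ge0),
\]
compatibly with pull-backs. The term with $a=0$ is $\Gr^k\bar\Ac$. By \S\ref{ss:dr}, the $\Gr^a\Rc$ are Hecke systems. Induction on $k$ shows that $\Gr^k\bar\Ac$ is a Hecke system and that it is coherent and bounded above. The same induction, with Lemma \ref{lem:rho} and Proposition \ref{prop:hodge}, gives $\varrho_s(\Gr^k\bar\Ac)<m^{b_S}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Over $X$, both systems are the filtered holomorphic de Rham complex of $\Ec$. So Proposition \ref{prop:extend} gives the existence and uniqueness of $u_t$.

Suppose first that no $t_S$ is an integer. By \eqref{eq:gr}, Lemma \ref{lem:wall}(a) and Proposition \ref{prop:coherent}, the complex $\Gr\Ls_t(\EE)$ is coherent and does not change when $t$ is perturbed. So the inequalities of Lemma \ref{lem:series}(b) are strict for it. The morphism $\Gr u_t$ commutes with $T$ and $U$. If it is an isomorphism on the strata of dimension greater than $\dim S$, then Proposition \ref{prop:hodge} and Lemma \ref{lem:cone} show that it is one along $S$. By induction, $u_t$ is a filtered quasi-isomorphism.

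For arbitrary $t$ this applies to $t^+$ and $t^-$. By Proposition \ref{prop:extend}, whose proof also applies to the pair $\DR(M_{t^+})$, $\Ls_{t^-}(\EE)$, the maps $u_{t^\pm}$ identify $\DR(M_{t^+})\to\DR(M_{t^-})$ with the inclusion $\Ls_{t^+}(\EE)\subset\Ls_{t^-}(\EE)$. Likewise $u_t$ is $u_{t^+}$ followed by the inclusion into $\Ls_t(\EE)$. So $\Ls_{t^+}(\EE)\subset\Ls_{t^-}(\EE)$ is a filtered quasi-isomorphism precisely when $t$ is not critical. Now (i) and (ii) follow from \eqref{eq:gr} and Proposition \ref{prop:criterion}. The assertion about the spectral sequence holds because our sheaves are fine and Saito's direct image under a projective morphism is strict.

For (iii), let $M$ be the intersection complex, which is pure. The sheaf $H^ki_S^*M$ vanishes for $k\ge d_S$ and has weights $\le w+k$. The sheaf $H^ki_S^!M$ vanishes for $k\le d_S$ and has weights $\ge w+k$. So the constituents have weight $\le w+d_S-1$ in the first case and $\ge w+d_S+1$ in the second. This gives (iii).

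Finally let $p$ be arbitrary. Lemmas \ref{lem:reg} and \ref{lem:wall} hold with the same proofs, with $\ell^p$ and Banach spaces in place of $\ell^2$ and Hilbert spaces. Our normalization of the weight is such that \eqref{eq:norms} is unchanged, so Lemma \ref{lem:series} and Proposition \ref{prop:extend} hold as well. On a Siegel set the volume form has density comparable to $r^{-2d}$ in the coordinates $\log r_\alpha$, and a ball of fixed radius in $D$ covers its image at most $O(r^{2d})$ times. By the Sobolev inequality, a section of $\Ss_t^{(p)}$ and its derivatives are therefore locally $O(r^{d-t})$. Conversely, such a bound implies that the section lies in $\Ss^{(p')}_{t^-}$ for every $p'$. We get inclusions
\[
\Ss^{(2)}_{t+\eps}\subset\Ss^{(p)}_{t}\subset\Ss^{(2)}_{t-\eps}\subset\Ss^{(p)}_{t-2\eps},
\]
where $\eps$ is added in every coordinate. If no $t_\alpha$ is an integer, the two composites of consecutive inclusions are (filtered) quasi-isomorphisms, and hence so are all three inclusions. For such $t$ the complexes therefore do not depend on $p$. In particular Proposition \ref{prop:coherent} holds for all $p$, and the remaining arguments apply unchanged.
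\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:extend}(a), with constant matrices $\mu$, also applies to Hecke systems of sheaves of vector spaces. So the underlying morphism of $u_t$ is the only one in that category which extends the identity of $\EE_\CC$. In particular it commutes with complex conjugation, and it identifies the conjugate Hodge filtrations as well. For $t=0$ and $p=2$ it is the isomorphism of the Zucker conjecture.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:coh}]
By \eqref{eq:gr} and Lemma \ref{lem:cusp}(a),
\[
\Gr^{n+i}\Ls_{t-k\tau}(\EE_0)[n]\cong\Ls_{t-k\tau}(\Vc\otimes\omega^k)=\Ls_t(\Vc)\otimes\omega^k .
\]
Being unique, the maps of Theorem \ref{thm:main} commute with $\End(\EE)$. The weights $(-k\tau)^\pm$ are not critical, so we get $\IC^\pm(\Vc)\cong\Ls_{0^\pm}(\Vc)$, compatibly with the natural maps. Assertion (ii) is now Proposition \ref{prop:criterion}. If $\Vc$ has regular infinitesimal character, then by Kostant's theorem it is a summand of one of the bundles $\Vc^{i,k}$ of Lemma \ref{lem:reg}, for a suitable $\EE$. So (iii) follows from Theorem \ref{thm:main}(iii).

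For (i), let $\mathcal H$ be the space of square integrable harmonic $(0,q)$-forms. These are eigenforms of the Casimir operator. By \cite{BG}, $\mathcal H$ is finite dimensional and consists of automorphic forms. By Langlands' criterion \cite[I.4.11]{MW}, the exponents of a square integrable automorphic form satisfy strict inequalities. So $\mathcal H$ lies in the global sections of $\Ls_{0^+}(\Vc)$, and we have maps
\[
\mathcal H\to H^q(X^*,\Ls_{0^+}(\Vc))\to H^q(X^*,\Ls_{0^-}(\Vc)).
\]
Suppose that $f\in\mathcal H$ equals $\db f'$ for a section $f'$ of $\Ls_{0^-}(\Vc)$. The two weights are reciprocal and $X$ is complete, so we may integrate by parts: $\langle f,f\rangle=\langle f',\db^*f\rangle=0$. So the composite is injective.

A closed section of $\Ls_{0^+}(\Vc)$ differs from its harmonic projection by an $L_2$-limit of exact forms. The exact forms are closed for the norm of $\Ls_{0^-}(\Vc)$, because that complex is coherent and so has finite dimensional global cohomology. The difference is therefore exact in $\Ls_{0^-}(\Vc)$. So the composite has the same image as the second map.
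\end{proof}

\end{document}
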